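\documentclass[12pt]{article}
\usepackage{latexsym,amsmath,amssymb}
\usepackage{times}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\qed}{{\hspace*{\fill}\mbox{$\Box$}}\medskip}
\newcommand{\pf}{\noindent{\em Proof: }}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Order by disorder in the fully frustrated Ising model on the
cubic lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The {\em fully frustrated Ising model} on $\Z^3$ is the
nearest-neighbour Ising model with couplings $\pm1$ whose product
around every unit square is $-1$. It has infinitely many periodic
ground states, because whole lines of spins can be reversed at no
cost. Simulations going back to 1985 indicate that it nevertheless
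orders at low temperature, into one of $24$ phases.

We prove this. At every sufficiently low positive temperature there
are exactly $24$ extremal periodic Gibbs measures, and every periodic
Gibbs measure is a mixture of them. In each, three quarters of the
spins are almost frozen, while the rest lie on parallel lines and have
magnetization exactly zero. As far as we know, even the existence of a
phase transition in this model had not been proved.

The proof is a coarse-grained Peierls argument. Chessboard estimates
show that a prescribed region is unlikely to resemble a prescribed
ground state. The gain per site is too small for a union bound over
ground states, and we sum instead over a much smaller family of
partial descriptions of them.
\end{abstract}

\section{Introduction and statement of the result}\label{sec-intro}

Give $\Z^3$ its nearest-neighbour graph structure. We write
$e_1,e_2,e_3$ for the unit vectors and read coordinate indices modulo
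$3$. A {\em plaquette} is a unit square of the lattice. Assign to the
edges the couplings
$$
J_{x,x+e_i}=(-1)^{x_{i+1}},
$$
so that the product of the couplings around each plaquette is $-1$.
(Any other choice of signs with this property gives the same model
after the spins on a fixed set are reversed.) The {\em fully
frustrated Ising model} has configurations $\sigma\in\{\pm1\}^{\Z^3}$
and formal Hamiltonian $-\sum_{xy}J_{xy}\sigma_x\sigma_y$.

Call an edge $xy$ {\em wrong} if $J_{xy}\sigma_x\sigma_y=-1$, and
write $U(\sigma)$ for the set of wrong edges. For an inverse
temperature $\beta$ set $\eps=e^{-2\beta}$. A probability measure on
configurations is a {\em Gibbs measure} if, given the spins outside
any finite set $\Lambda$, each configuration in $\Lambda$ has
probability proportional to $\eps^n$, where $n$ is the number of wrong
edges meeting $\Lambda$. It is {\em periodic} if it is invariant under
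$N\Z^3$ for some $N\geq1$, and {\em extremal} if it is not a proper
mixture of two different Gibbs measures. (For background see
{\em e.g.} \cite{FV,Georgii}.)

Every plaquette has one or three wrong edges. Conversely, an edge set
with this property is $U(\sigma)$ for exactly two configurations
$\pm\sigma$. By a {\em ground state} we mean a configuration with just
one wrong edge in each plaquette. The simplest ones are as follows.
For $s=(s_1,s_2,s_3)\in(\Z/2\Z)^3$ set
\begin{equation}\label{eq-Us}
U_s=\bigcup_{i=1}^3\bigl\{\{x,x+e_i\}:\ x_{i+1}\equiv s_{i+1},\
x_{i+2}\equiv s_{i+2}+1\bigr\},
\end{equation}
all congruences being modulo $2$. This set has one edge in each
plaquette. Both $J$ and $U_s$ are constant along every coordinate
line, so the two corresponding ground states are $2\Z^3$-periodic.

A {\em type} is a triple $\tau=(i,s_{i+1},s_{i+2})$, consisting of a
{\em direction} $i$ and values for the other two bits. There are $12$
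types. The {\em chains} of $\tau$ are the lines in direction $i$ given
by
$$
x_{i+1}\equiv s_{i+1}+1,\qquad x_{i+2}\equiv s_{i+2},
$$
and the {\em frame} of $\tau$ is the set of sites not on a chain. For
either value of $s_i$, no edge along a chain lies in $U_s$, and
exactly two of the four edges joining a chain site to the frame do.
Thus the frame exerts no field on the chains, and reversing any set of
chains gives another ground state. Reversing all of them changes
$s_i$. A {\em pattern} of type $\tau$ is a function
$\phi:\Z^3\to\{0,\pm1\}$ that vanishes on the chains and agrees on the
frame with one of these ground states. Each type has two patterns,
$\pm\phi$, so there are $24$ patterns in all.

\medskip

The planar version of the model was introduced by Villain
\cite{Villain}, to separate the effects of frustration in a spin glass
from those of randomness. It is exactly solvable and does not order at
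any positive temperature. Higher dimensions were taken up by Derrida,
Pomeau, Toulouse and Vannimenus \cite{DPTV}, and the ground states and
the transition in three dimensions were studied by Chui, Forgacs and
Hatch \cite{CFH}. From a Landau--Ginzburg--Wilson analysis,
Blankschtein, Ma and Berker \cite{BMB} predicted a weakly first order
transition to a regime with $16$ phases. In simulations at lower
temperatures, Diep, Lallemand and Nagai \cite{DLN} found instead $24$
partially disordered phases. Bernardi, Hukushima and Takayama
\cite{BHT} later observed both regimes, separated by a second
transition; see also \cite{NHD}. The low-temperature behaviour is an
example of {\em order by disorder} \cite{VBCC}: it is thermal
fluctuations, and not energy, that choose among the ground states.

None of these predictions about the phases on $\Z^3$ seems to have
been proved. Pirogov--Sinai theory needs finitely many periodic ground
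states. Its extension by Bricmont and Slawny \cite{BS} allows
infinitely many, but produces phases that are small perturbations of
single ground states, and the phases here are not of that kind. The
closest rigorous work is that of Hadas and Peled \cite{HP}, who showed
that dense random packings of $2\times2$ squares on $\Z^2$, in which
whole columns can slide, have exactly four extremal periodic Gibbs
measures. Recently He \cite{He} established a columnar phase in a
three-dimensional monomer--tetramer model with attractive
interactions.

In the present paper we determine all periodic Gibbs measures of the
fully frustrated model at low temperature.

\begin{thm}\label{thm-main}
There are constants $c,\beta_0>0$ such that for every
$\beta\geq\beta_0$ the fully frustrated Ising model on $\Z^3$ has
exactly $24$ Gibbs measures that are both extremal and periodic, and
every periodic Gibbs measure is a convex combination of them. They are
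$2\Z^3$-invariant, and can be indexed by the patterns in such a way
that $\mu_\phi$ has the following properties.
\begin{enumerate}
\item[(i)] If $x$ is in the frame, then
$\mu_\phi(\sigma_x=\phi(x))\geq1-e^{-c\beta}$.
\item[(ii)] If $x$ is on a chain, then $\mu_\phi(\sigma_x)=0$.
\item[(iii)] If $x$ and $y$ are at distance $n$ on a chain whose
edges have coupling $J$, then
$|\mu_\phi(\sigma_x\sigma_y)-(J\tanh\beta)^n|\leq e^{-c\beta}$.
\end{enumerate}
\end{thm}

In an extremal Gibbs measure, covariances of distant spins tend to
$0$. So the model has long-range order, but its order parameter does
not saturate as the temperature falls.

\begin{cor}\label{cor-lro}
There is a constant $c>0$ such that for all large $\beta$ and every
periodic Gibbs measure $\mu$,
$$
\frac34-e^{-c\beta}\ \leq\ \lim_{v\in2\Z^3,\ v\to\infty}\
\frac18\sum_{x\in\{0,1\}^3}\mu(\sigma_x\sigma_{x+v})\ \leq\ \frac34 .
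$$
\end{cor}

We say nothing about non-periodic Gibbs measures, or about the
intermediate regime with $16$ phases.

\medskip

To show that each pattern accounts for only one measure we use a
criterion of van den Berg \cite{vdB}. A {\em disagreement path} for
configurations $\sigma,\sigma'$ is a self-avoiding path along which
$\sigma_x\neq\sigma'_x$.

\begin{thm}\label{thm-vdb}
Let $\mu$ and $\mu'$ be Gibbs measures of the same nearest-neighbour
Ising model on $\Z^3$. If $\mu\times\mu'$-almost surely there is no
infinite disagreement path, then $\mu=\mu'$.
\end{thm}

\section{Overview of the proof of Theorem \ref{thm-main}}
\label{sec-overview}

If the frame is frozen in a pattern, then the chains are independent
one-dimensional Ising models. They have domain walls about $1/\eps$
apart, and contribute about $\eps/4$ per site to the logarithm of the
partition function. This small gain is the only source of order.

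In Section \ref{subsec-cells} we give each unit cube of minimal energy
a {\em state} $s=(s_1,s_2,s_3)$. The bit $s_i$ is conserved along
direction $i$ until it meets a {\em defect}, a plaquette with three
wrong edges. Defects never occur alone, and an isolated pair of them
reverses a bit along some row. So a region in which the states are
nearly prescribed cannot support many isolated pairs, and loses the
gain described above. Our main lemma, Lemma \ref{lem-main}, makes this
precise: for any set $S$ of unit cubes and any prescription of their
states, the prescription is nearly correct with probability at most
$3\exp\{-c\eps|S|\}$.

We apply this in boxes of side $m$, with $m$ a little smaller than
$1/\eps$, so that most rows of a box contain no defect. Two adjacent
defect-free rows that carry different bits form a {\em stick}. We want
to show that all sticks in a typical box are parallel, since the box
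then has a well-defined type. This is not true of ground states in
general: one can reverse well-separated lines in all three directions.
Nor can we exclude such ground states one at a time. There are
$\exp\{\Theta(m^2)\}$ ground states in a box, and the main lemma gains
only $\exp\{-c\eps m^3\}$.

Instead we record only a {\em sketch}. A stick forces the value of one
bit throughout most of its layer. If sticks of all three directions
are plentiful, then on a product set of positive density almost all
states are determined by one bit for each layer. There are at most
$27^m$ such descriptions, and $m\ll\eps m^3$, so now the union bound
succeeds. Replacing the objects in a Peierls sum by a small family of
coarse approximations is a technique of Sapozhenko \cite{Sap}, used
for lattice contours by Galvin and Kahn \cite{GK} and for several
contours at once by Galvin \cite{Galvin}. The details are in Section
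\ref{subsec-boxes}.

Inside a typical box, an error in the frame requires three defects
near to each other. Such triples are much rarer than domain walls in
the chains. In Section \ref{subsec-proof} we use this to run a Peierls
argument with long thin bricks, which fixes the pattern and also
verifies the hypothesis of Theorem \ref{thm-vdb}. The main lemma is
proved in Section \ref{sec-lemma}.

Several features of this plan are due to Hadas and Peled \cite{HP}:
detecting a direction by sticks at a mesoscopic scale, using
chessboard estimates for all periodic Gibbs measures, and finishing
with disagreement percolation. The analysis of defects, the estimate
for arbitrary sets $S$ and the treatment of sticks that avoid each
other in three dimensions are particular to the present argument.

\section{Proof of Theorem \ref{thm-main}}\label{sec-proof}

From here on $\eps$ is assumed to be sufficiently small. The letters
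$c$ and $C$ denote positive absolute constants that may change from
line to line.

\subsection{Cells and defects}\label{subsec-cells}

A {\em cell} is a unit cube of the lattice, named by its least corner.
An {\em $i$-row} is a line of cells in direction $i$, and a
{\em $k$-layer} is the set of cells with a given $k$th coordinate.
Distances are measured in the maximum norm, and edges, plaquettes and
cells are located at their centres. Two distinct plaquettes are
{\em close} if their distance is at most $2$.

A {\em defect} is a plaquette with three wrong edges, and its fourth
edge is its {\em gap}. Write $D=D(\sigma)$ for the set of defects. A
cell is {\em good} if none of its faces is a defect, and {\em bad}
otherwise.

The wrong edges of a good cell match its six faces in adjacent pairs.
The octahedron has eight perfect matchings, and the eight sets $U_s$
have distinct restrictions to a cell. So on a good cell $U(\sigma)$
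agrees with exactly one $U_s$, and we call $s$ the {\em state} of the
cell.

\begin{lemma}\label{lem-match}
Suppose that two good cells share a face in the plane $x_i=t$. Then
they have the same $s_i$. If they differ in $s_{i+1}$ then
$s_i\not\equiv t$, and if they differ in $s_{i+2}$ then $s_i\equiv t$.
In particular they differ in at most one bit.
\end{lemma}

\pf We read off the wrong edge of the common face from (\ref{eq-Us}).
If $s_i\equiv t$ it has direction $i+2$, and its position determines
$s_{i+1}$. If $s_i\not\equiv t$ it has direction $i+1$, and its
position determines $s_{i+2}$. \qed

The model has all the symmetries of the lattice. If $g$ is an
automorphism of $\Z^3$, then the image of $J$ under $g$ also has
product $-1$ around each plaquette. Hence there are signs $\eta_x$,
unique up to a global sign, such that the map $T$ given by
$(T\sigma)_{gx}=\eta_x\sigma_x$ satisfies $U(T\sigma)=gU(\sigma)$. The
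signs are $2\Z^3$-periodic, because both sets of couplings are
constant along coordinate lines. We call such a map $T$ a
{\em symmetry}. Symmetries preserve the classes of Gibbs, periodic and
extremal measures.

The set $gU_s$ has no defects and is invariant under reflection in
every plane $x_i=t$, $t\in\Z$. It is therefore determined by its
restriction to one cell, and is some $U_{s'}$. Since $s_i$ records the
directions of the wrong edges in the faces normal to $e_i$, the map
$s\mapsto s'$ permutes the bits as $g$ permutes the directions and
then adds a constant vector. The chains of $(i,s_{i+1},s_{i+2})$ are
the diagonal neighbours of the lines of $U_s$ in direction $i$. It
follows that symmetries permute the patterns. They do so transitively,
since automorphisms are transitive on the $12$ families of chains and
$\sigma\mapsto-\sigma$ is a symmetry.

\begin{lemma}\label{lem-defect}
Suppose that exactly one face $p$ of a cell is a defect, and that $p$
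is normal to $e_k$. Call the four neighbours of the cell in its
$k$-layer {\em lateral}.
\begin{enumerate}
\item[(i)] If $i\neq k$ and both lateral neighbours in direction $i$
are good, then they differ in $s_i$.
\item[(ii)] If the lateral neighbour on the side opposite the gap of
$p$ is good, then it differs in $s_k$ from every other good lateral
neighbour.
\end{enumerate}
Moreover, in any configuration,
\begin{enumerate}
\item[(iii)] every defect is close to another defect.
\end{enumerate}
\end{lemma}

\pf By symmetry we may take the cell to be $(0,0,0)$ and
$p=[0,1]^2\times\{0\}$, with its gap at $x_2=1$. The faces $x_1=0$,
$x_1=1$ and $x_2=0$ of the cell each contain a wrong edge of $p$. So
no edge of the cell in direction $3$ is wrong, and the wrong edge of
the face $x_2=1$ is the one at $x_3=1$. By (\ref{eq-Us}), the
following neighbours, when good, have the following bits:
\begin{equation}\label{eq-table}
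\begin{array}{c|ccccc}
 &(-1,0,0)&(1,0,0)&(0,-1,0)&(0,1,0)&(0,0,1)\\ \hline
s_1&1&0& & & \\
s_2& & &0&1&1\\
s_3&0&0&1&0&0
\end{array}
\end{equation}
This gives (i) and (ii).

For (iii), suppose that no defect is close to $p$. Then
(\ref{eq-table}) applies, and all the cells named below are good. Let
$Y=(0,-1,0)$ and $Y'=(0,-1,1)$. The cell $Y'$ is adjacent to $(0,0,1)$
in direction $2$, so it has $s_2=1$. Thus $Y$ and $Y'$ differ in
$s_2$, and so have the same value $t\in\{0,1\}$ of $s_1$. Let $X$ and
$X'$ be their neighbours across the plane $x_1=t$. By Lemma
\ref{lem-match} these have $s_1=t$, and have $s_2=0$ and $s_2=1$
respectively. As $s_2$ changes across the plane $x_3=1$, the cell $X$
has $s_3=1$. But by (\ref{eq-table}) the cell $X+e_2$ has $s_1=t+1$
and $s_3=0$. So two adjacent good cells differ in two bits, a
contradiction. \qed

The {\em cells of} a plaquette are the two cells having it as a face.
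Given distinct plaquettes $p$ and $p'$, consider the four rows that
are parallel to $p$ and pass through a cell of $p$. Call such a row
{\em exposed} if it contains no cell of $p'$.

\begin{lemma}\label{lem-exposed}
If $p$ and $p'$ have a cell in common, then there are exposed rows in
two different directions. Otherwise each cell of $p'$ lies on at most
one of the four rows. In either case some row is exposed.
\end{lemma}

\pf In the first case, the plane of $p$ separates the other cell of
$p$ from both cells of $p'$, so both rows through that cell are
exposed. For the second, the four rows meet only in cells of $p$. \qed

\subsection{The main lemma}\label{subsec-main}

Divide each $k$-layer into $5\times5$ squares of cells along the
planes $x_i\in5\Z$, $i\neq k$, and call these squares
{\em $k$-tiles}. A $k$-tile is {\em dull} if all its cells are good,
the bits $s_{k+1}$ and $s_{k+2}$ are constant on it, and $s_k$ does
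not change between any two of its cells that are adjacent in direction
$k+1$. Otherwise it is {\em lively}.

\begin{lemma}\label{lem-main}
There are constants $C_0,\theta>0$ such that for all small $\eps$,
every periodic Gibbs measure $\mu$ has the following properties.
\begin{enumerate}
\item[(a)] For every finite set $P$ of plaquettes,
$\mu(P\subseteq D)\leq3(4\sqrt\eps)^{|P|}$.
\item[(b)] For every finite set $S$ of cells, the probability that
more than $C_0\eps|S|$ of them are bad is at most $3\exp\{-\eps|S|\}$.
\item[(c)] For every $k$ and every finite set $S$ of $k$-tiles, the
probability that at most $\theta|S|$ of them are lively is at most
$3\exp\{-\eps|S|/20\}$.
\item[(d)] For every finite set $S$ of cells, each with a prescribed
state, the probability that all but at most $\theta|S|$ of them are
good and have their prescribed states is at most
$3\exp\{-\eps|S|/20\}$.
\end{enumerate}
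\end{lemma}

The proof is given in Section \ref{sec-lemma}. In the rest of this
section we derive Theorem \ref{thm-main}. Fix integers $r,m,M$ such
that $10\mid r$, $2r\mid m$, $m\mid M$ and
\begin{equation}\label{eq-scales}
r=\Theta(\eps^{-0.02}),\qquad m=\Theta(\eps^{-0.99}),\qquad
M=\Theta(\eps^{-1.1}),
\end{equation}
and set $\delta=C_0\eps m$. What matters is that $\delta$ and
$Mr^8\eps^{3/2}$ are at most $\eps^c$, while $\eps mr$ and $\eps M$
are at least $\eps^{-c}$.

\subsection{Regular boxes}\label{subsec-boxes}

A {\em box} is a cube of $m^3$ cells whose corners lie in
$(m/2)\Z^3$. When a box has been fixed, rows and layers are understood
to be restricted to it. Each layer can be divided in two ways into
$m/r$ parallel rectangles of $m\times r$ cells, and we call these
rectangles {\em strips}. The tiles of a strip in a $k$-layer are the
$k$-tiles that it contains.

A {\em sketch} in a box consists of a set $I_j$ of at least
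$\theta m/10$ of the $j$-layers and a function $f_j:I_j\to\Z/2\Z$, for
each $j\in\{1,2,3\}$. Its {\em domain} is the set of cells whose
$j$-layer belongs to $I_j$ for every $j$. For such a cell the sketch
prescribes the state in which $s_{j+2}$ is the value of $f_j$ on the
$j$-layer of the cell. It {\em fails} at the cell unless the cell is
good and has that state. A box is {\em regular} if
\begin{enumerate}
\item[(R1)] every strip contains at most $\delta r$ bad cells;
\item[(R2)] in every strip, more than a proportion $\theta$ of the
tiles are lively; and
\item[(R3)] every sketch fails on more than a proportion $\theta$ of
its domain.
\end{enumerate}

\begin{lemma}\label{lem-irregular}
In a periodic Gibbs measure, any $n\geq1$ distinct boxes are all
irregular with probability at most $m^{-100n}$.
\end{lemma}

\pf If they are all irregular, then some $n'=\lceil n/24\rceil$ of
them have no cells in common and violate the same condition. There are
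at most $3\cdot2^n$ choices for these boxes and the condition. In each
of the $n'$ boxes choose a strip or a sketch that witnesses the
violation. A box has at most $6m^2$ strips and at most $27^m$
sketches.

For (R1) and (R3), apply parts (b) and (d) of Lemma \ref{lem-main} to
the union of the strips or of the domains. Summing over the witnesses
gives the bounds
$$
3\left(6m^2e^{-\eps mr}\right)^{n'}\qquad\mbox{and}\qquad
3\left(27^me^{-c\eps m^3}\right)^{n'}.
$$
For (R2), at least a third of the strips lie in $k$-layers for the
same $k$, and part (c) applied to these gives
$3(6m^2e^{-c\eps mr})^{n'}$. By (\ref{eq-scales}) the total is at most
$\exp\{-\eps^{-c}n\}\leq m^{-100n}$. \qed

The rest of this subsection is deterministic. Fix a regular box. A row
is {\em clean} if all its cells are good; by Lemma \ref{lem-match} the
bit $s_i$ is constant on a clean $i$-row, and we call it the
{\em value} of the row. A cell is {\em clean} if the three rows
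through it are clean, and a tile is {\em clean} if all its cells are.

By (R1) each layer has at most $\delta m$ bad cells. Consider a strip.
At most $\delta r$ of the rows running along it are not clean. At most
$\delta m$ of the rows crossing it within its layer are not clean. The
rows normal to it lie in $r$ layers, so at most $\delta mr$ of these
are not clean. Hence
\begin{equation}\label{eq-unclean}
\mbox{at most $3\delta mr$ cells of a strip, and $3\delta m^3$ cells of
the box, are not clean.}
\end{equation}
Since $\delta$ is small, (R2) now shows that
\begin{equation}\label{eq-lively}
\mbox{every strip contains at least $\theta mr/50$ clean lively
tiles.}
\end{equation}

An {\em $i$-stick} is a pair of adjacent clean $i$-rows with different
values. If two adjacent clean cells differ in $s_i$, then the $i$-rows
through them form an $i$-stick. So the definition of a lively tile
gives the following.
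\begin{equation}\label{eq-tile}
\parbox{0.82\textwidth}{Through every clean lively $k$-tile there
passes either a stick lying in the $k$-layer of the tile, or a
$k$-stick lying in a $(k+2)$-layer.}
\end{equation}
Here both rows of the stick meet the tile.

\begin{lemma}\label{lem-type}
For every regular box there is a unique type $\tau$, with direction
$i$ say, such that for each $j\neq i$ all clean $j$-rows have the
value $s_j$ specified by $\tau$. For $j\neq i$, the bit $s_j$ also
takes this value on every run of $2r$ consecutive good cells in a
$j$-row of the box. Two regular boxes that differ by a translation
$(m/2)e_k$ have the same type.
\end{lemma}

\pf Let $\{i,j,k\}=\{1,2,3\}$. We first claim that
\begin{equation}\label{eq-force}
\parbox{0.82\textwidth}{if a $k$-layer contains an $i$-stick, then
$s_j$ is constant on the stick, and every clean $j$-row in that layer
or in an adjacent $k$-layer has this constant as its value.}
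\end{equation}
The two rows of the stick are separated by a plane $x_j=t$, across
which $s_i$ changes. By Lemma \ref{lem-match} this forces $s_j$ to
take a value $b$ that depends only on $i$, $j$ and $t$. Every $j$-row
of the layer crosses the stick, so the clean ones have value $b$. Now
take a clean $j$-row in an adjacent layer. Its two cells next to the
plane $x_j=t$ are adjacent to two cells of the stick. If its value
were not $b$, each of them would differ from its neighbour on the
stick in $s_j$, and so agree with it in $s_i$. Then $s_i$ would change
across $x_j=t$ on this row too, forcing its value to be $b$. This
proves (\ref{eq-force}).

Say that a layer has {\em kind} $i$ if it contains an $i$-stick, and
is {\em blank} if it contains no stick. By (\ref{eq-force}) a layer
has at most one kind, and adjacent parallel layers that are not blank
have the same kind. Every layer contains clean rows in both of its
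directions, so (\ref{eq-force}) also gives:
\begin{equation}\label{eq-noblank}
\parbox{0.82\textwidth}{if no $k$-layer is blank, then all $k$-layers
have the same kind $i$, and all clean rows of the box in the third
direction $j$ have the same value.}
\end{equation}
On the other hand,
\begin{equation}\label{eq-blank}
\parbox{0.82\textwidth}{if some $k$-layer is blank, then at least
$\theta m/10$ of the $(k+2)$-layers have kind $k$.}
\end{equation}
Indeed, by (\ref{eq-lively}) the blank layer has at least
$\theta m^2/50$ clean lively tiles. By (\ref{eq-tile}) each meets a
$(k+2)$-layer of kind $k$, and each $(k+2)$-layer meets only $m/5$
tiles of the blank layer.

Suppose that there are blank layers in all three directions. Let $I_j$
be the set of $j$-layers of kind $j+1$, and let $f_j$ assign to each
of them the common value of its clean $(j+2)$-rows. By
(\ref{eq-force}) and (\ref{eq-blank}) this defines a sketch, and it is
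correct at every clean cell of its domain. By (\ref{eq-unclean}) it
fails at no more than $3\delta m^3\leq\theta(\theta m/10)^3$ cells,
contrary to (R3).

So for some $k$ no $k$-layer is blank. Let $i$ and $j$ be as in
(\ref{eq-noblank}). The box then has an $i$-stick and no $j$-stick, so
by (\ref{eq-blank}) no $j$-layer is blank. Apply (\ref{eq-noblank}) to
the $j$-layers. Their kind cannot be $k$, since then all clean
$i$-rows would have the same value. So it is $i$, and all clean
$k$-rows have the same value. This gives the type $\tau$.

The type can be read off from any clean lively tile: the state is not
constant on such a tile, so $s_i$ is the one bit that varies, and the
other two have the values specified by $\tau$. This proves uniqueness.
Two boxes that differ by $(m/2)e_k$ share $m/2$ of their $k$-layers.
By (\ref{eq-lively}) these layers contain at least $\theta m^3/100$
lively $k$-tiles that are clean in the first box. By
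(\ref{eq-unclean}) one of them is also clean in the second, so the
types agree.

Finally, let $j$ be either direction other than $i$, let $k$ be the
third, and consider a run of $2r$ good cells in a $j$-row. It crosses
completely some strip of its $k$-layer whose long side has direction
$i$. All sticks are $i$-sticks, so by (\ref{eq-lively}) and
(\ref{eq-tile}) this strip contains an $i$-stick. The run meets the
stick, and $s_j$ is constant along the run, so by (\ref{eq-force}) it
has the value specified by $\tau$. \qed

A {\em frame edge} is an edge with both ends in the frame. A
configuration is {\em correct} at a frame edge $xy$ of type $\tau$ if
$\sigma_x\sigma_y=\phi(x)\phi(y)$ for the patterns $\pm\phi$ of that
type.

\begin{lemma}\label{lem-frame}
Consider a regular box of type $\tau$, and a frame edge $\xi$ inside
it at distance at least $10r$ from its boundary. If there are at most
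two defects within distance $10r$ of $\xi$, then the configuration is
correct at $\xi$.
\end{lemma}

\pf We use only the statement about runs in Lemma \ref{lem-type},
which is preserved by symmetries, so we may suppose that $\tau$ has
direction $1$. Call a cell {\em aligned} if it is good and has the
bits $s_2,s_3$ specified by $\tau$. It is enough to show that $\xi$ is
an edge of an aligned cell. If there is no defect within distance $3r$
of $\xi$, this is immediate from Lemma \ref{lem-type}.

Otherwise, by Lemma \ref{lem-defect}(iii), there are exactly two
defects $p,p'$ within distance $10r$ of $\xi$, and both are within
distance $3r+2$. From now on we consider only cells within distance
$4r$ of $\xi$. By Lemma \ref{lem-type}, for $j\in\{2,3\}$,
\begin{equation}\label{eq-between}
\parbox{0.82\textwidth}{a good cell has the specified $s_j$ unless its
$j$-row contains cells of $p$ or $p'$ on both sides of it.}
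\end{equation}
By Lemma \ref{lem-defect}(i), then, no $2$-row or $3$-row is exposed.
Lemma \ref{lem-exposed} shows that $p$ and $p'$ have no common cell
and that $p$ is not normal to $e_1$. By symmetry let $p$ be normal to
$e_3$. Each of the two $2$-rows through the cells of $p$ contains a
cell of $p'$, so $p'$ is a translate of $p$ in direction $2$.

By (\ref{eq-between}) all good cells now have the same $s_3$. Each of
the four bad cells has at least three good lateral neighbours, so by
Lemma \ref{lem-defect}(ii) its lateral neighbour opposite the gap is
bad. Therefore $p$ and $p'$ share an edge $\xi^*$, which is opposite
the gap in each of them. The bad cells are the four cells around
$\xi^*$, and by (\ref{eq-between}) all the other cells are aligned. So
it remains to see that $\xi\neq\xi^*$.

Translate so that whichever of $p,p'$ has the larger second coordinate
is in the position used for (\ref{eq-table}). Then $\xi^*$ lies on the
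line $x_2=x_3=0$, and the aligned cell $(0,1,0)$ has
$(s_2,s_3)=(1,0)$. So this line is a chain, and $\xi^*$ is not a frame
edge. \qed

\subsection{The proof of Theorem \ref{thm-main}}\label{subsec-proof}

Fix a direction $i$. Partition the sites into {\em bricks}, the
translates of
$$
\{x:\ 0\leq x_i<M,\ 0\leq x_{i+1},x_{i+2}<r\}
$$
by multiples of its side lengths. We identify the set of bricks with
$\Z^3$. Two bricks are {\em $*$-adjacent} if they are at distance $1$
in the maximum norm on this copy of $\Z^3$; without the star,
adjacency and connectivity are those of nearest neighbours.

Suppose that some boxes and some bricks have been declared to be
{\em flaws}. A flawed brick {\em covers} itself, and a flawed box
covers the bricks that it meets. A brick is {\em sound} if no flaw
covers it. A {\em cluster} is a $*$-component of the set of bricks
that are not sound. The {\em hull} of a cluster is its union with the
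finite components of its complement. A brick is {\em free} if it lies
in no hull. The next lemma is the Peierls argument.

\begin{lemma}\label{lem-peierls}
Fix $\kappa>0$. Suppose that the flaws are random, and that for each
$n\geq1$ any $n$ boxes are all flaws with probability at most
$m^{-40n}$, and any $n$ bricks are all flaws with probability at most
$\eps^{\kappa n}$. Then for small $\eps$ each brick is free with
probability at least $1-\eps^{\kappa'}$, where $\kappa'>0$ depends
only on $\kappa$. Almost surely, all free bricks lie in a single
component of the set of sound bricks, and every component of the set
of bricks that are not free is finite.
\end{lemma}

\pf Give a brick size $1$ and a box size $m$. Suppose that a cluster
contains the brick $v$ and a brick at distance at least $j\geq0$ from
$v$. Then there is a sequence of distinct flaws, of total size at
least $j+1$, in which the first covers $v$ and consecutive ones cover
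equal or $*$-adjacent bricks. Given one term of such a sequence, there
are at most $26$ choices for the next if both are bricks, and at most
$m^2$ otherwise. The total size is at most the product of the doubled
sizes. By the Cauchy--Schwarz inequality, $n_1$ given bricks and $n_2$
given boxes are all flaws with probability at most
$\eps^{\kappa n_1/2}m^{-20n_2}$. Weighting each sequence by the square
of its total size, we find that our supposition has probability at
most
\begin{equation}\label{eq-reach}
\frac{1}{(j+1)^2}\sum_{n\geq1}\left(C\eps^{\kappa/2}+Cm^{-14}\right)^n
\leq\frac{\eps^{\kappa'}}{2(j+1)^2}.
\end{equation}
In particular all clusters are almost surely finite.

If $v$ is in the hull of a cluster, then the cluster contains $v+je_1$
and $v-j'e_1$ for some $j,j'\geq0$. Summing (\ref{eq-reach}) over $j$,
the expected number of clusters whose hull contains $v$ is at most
$\eps^{\kappa'}$. This gives the first assertion, and shows that
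almost surely every hull lies in a maximal one.

Distinct clusters $K,K'$ are not $*$-adjacent, so each lies in one
component of the complement of the other. If either of these two
components is finite, the hulls are nested. If not, the hull of $K$
together with its $*$-neighbours is a connected set that avoids $K'$
and contains $K$, so it avoids the hull of $K'$. Thus distinct maximal
hulls are disjoint and not adjacent, and each component of the set of
bricks that are not free lies in a single hull. So it is finite.

Lastly, suppose that $v$ and $v'$ lie in different components of the
set of sound bricks, and let $A$ be the component of $v$. Consider the
bricks outside $A$ that have a neighbour in $A$ and can be joined to
$v'$ by a path avoiding $A$. For any connected $A\subseteq\Z^3$ this
set is $*$-connected \cite[Lemma 2]{Timar}. Here it contains no sound
brick, and it separates $v$ from $v'$. So one finite cluster separates
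$v$ from $v'$, and at least one of them is in its hull. \qed

\noindent{\bf The pattern of a configuration.} Let $\mu$ be a periodic
Gibbs measure. Call a brick {\em crowded} if within distance $11r$ of
it there are three defects whose mutual distances are at most $20r$.
There are $O(Mr^8)$ possible triples for each brick. Among any $n$
bricks we can find $n'\geq cn$ whose $11r$-neighbourhoods are
disjoint. By Lemma \ref{lem-main}(a), the $n$ bricks are all crowded
with probability at most
\begin{equation}\label{eq-crowded}
3\left(CMr^8\eps^{3/2}\right)^{n'}\leq\eps^{cn}.
\end{equation}
Declare the irregular boxes and the crowded bricks to be flaws. By
Lemma \ref{lem-irregular} and (\ref{eq-crowded}), Lemma
\ref{lem-peierls} applies.

Let $B$ be a sound brick, and $B^+$ the set of sites within distance
$1$ of it. The boxes that meet $B$ are regular, and their corners form
a rectangular piece of $(m/2)\Z^3$. By Lemma \ref{lem-type} they have
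a common type $\tau$. Each edge of $B^+$ lies at depth at least $m/5$
in one of them, so by Lemma \ref{lem-frame} the configuration is
correct at all frame edges of $B^+$. The part of the frame in $B^+$ is
connected, so on it $\sigma$ agrees with one of the two patterns of
type $\tau$. We call this the pattern of $B$.

Adjacent sound bricks meet a common box and their enlargements share
frame sites, so they have the same pattern. By Lemma
\ref{lem-peierls}, almost surely there are free bricks and they all
have the same pattern, which we denote by $\Phi_i(\sigma)$.

Say that $\mu$ {\em has pattern} $\phi$ if
$\Phi_1=\Phi_2=\Phi_3=\phi$ almost surely. Choose a multiple $N$ of
$M$ such that $\mu$ is $N\Z^3$-invariant. Then $\mu$ is a mixture of
$N\Z^3$-ergodic Gibbs measures \cite[Chapter 14]{Georgii}. The
functions $\Phi_i$ are $N\Z^3$-invariant, so in each ergodic component
they are almost surely constant. The three constants are equal,
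because with positive probability the brick containing the origin is
free for all three choices of $i$, and these three bricks meet a
common box and share frame sites. Thus
\begin{equation}\label{eq-mixture}
\parbox{0.82\textwidth}{every periodic Gibbs measure is a mixture of
periodic Gibbs measures each of which has a pattern.}
\end{equation}

\medskip

\noindent{\bf Uniqueness for a given pattern.} Let $\mu$ and $\mu'$ be
periodic Gibbs measures with pattern $\phi$, and let $(\sigma,\sigma')$
have law $\mu\times\mu'$. Use bricks whose long side is parallel to
the chains of $\phi$. Call a brick {\em split} if it meets some chain
in a segment $I$ such that $\sigma=\sigma'=\phi$ at all frame
neighbours of $I$, and $\sigma\neq\sigma'$ at every site of $I$.

Take $n'$ pairwise non-adjacent bricks and one such segment in each;
there are at most $r^{2n'}$ choices of segments. Condition on
$\sigma'$, and on $\sigma$ outside the segments. The segments are then
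independent. If the frame neighbours of $I$ agree with $\phi$, the
weight of a configuration in $I$ is proportional to $\eps^h$, where
$h$ is the number of wrong edges among the $M+1$ chain edges that meet
$I$. The only constraint on the set of these wrong edges is the parity
of $h$. So no configuration in $I$ has conditional probability more
than
$$
\frac{2}{(1+\eps)^{M+1}-(1-\eps)^{M+1}}\leq e^{-\eps M/2}.
$$
Among any $n$ bricks at least half are pairwise non-adjacent, so $n$
bricks are all split with probability at most
$(r^2e^{-\eps M/2})^{n/2}\leq\eps^n$.

Now declare a box to be a flaw if it is irregular in either
configuration, and a brick to be a flaw if it is split or is crowded
in either configuration. Of $n$ flawed boxes at least $n/2$ are flawed
for the same reason, and of $n$ flawed bricks at least $n/3$. So Lemma
\ref{lem-peierls} applies again. A brick that is free for the pair is
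free for each configuration, and hence has pattern $\phi$ in both. In
such a brick a disagreement path can only move along a chain. Since
the brick is not split, a path that enters it cannot leave it again.
Hence an infinite disagreement path would eventually stay among the
bricks that are not free, and almost surely this is impossible.

By Theorem \ref{thm-vdb}, $\mu=\mu'$. We write $\mu_\phi$ for this
measure when it exists. It is extremal: if it is a proper mixture of
Gibbs measures $\nu$ and $\nu'$, then $\nu\times\nu'$ is absolutely
continuous with respect to $\mu_\phi\times\mu_\phi$, and Theorem
\ref{thm-vdb} gives $\nu=\nu'$. By (\ref{eq-mixture}) every periodic
Gibbs measure is a convex combination of the $\mu_\phi$, so these are
precisely the extremal periodic Gibbs measures.

\medskip

\noindent{\bf Properties of $\mu_\phi$.} Each brick is free with
probability at least $1-\eps^c$, which gives (i).

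Let $I$ be a segment of a chain with at most $5M$ sites. With
probability $1-O(\eps^c)$ all its frame neighbours agree with $\phi$.
On this event, given the spins outside $I$, the spins in $I$ form a
one-dimensional Ising model with no field and with fixed spins at the
two ends. Put $t=\tanh\beta$, so that $t^M\leq e^{-\eps M}$. The joint
law of the spins at distance at least $M$ from both ends is within
$O(t^M)$, in total variation, of their law in the infinite chain. In
that law the spins have mean $0$ and correlation $(Jt)^n$ at distance
$n$.

Taking $I$ to consist of the sites within distance $2M$ of $x$ gives
(iii) for $n\leq M$. Taking the sites within distance $M$ of $x$ gives
(iii) for $n>M$, where both terms are $O(\eps^c)$, and also gives
$\mu_\phi(\sigma_x)=O(\eps^c)$. Together with (i), we have
\begin{equation}\label{eq-onepoint}
|\mu_\phi(\sigma_x)-\phi(x)|\leq1/4\qquad\mbox{for all }x\in\Z^3.
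\end{equation}
In particular, different patterns give different measures.

A periodic Gibbs measure exists (take a limit point of the measures on
even tori), so $\mu_\phi$ exists for some $\phi$. Its image under a
symmetry $T$ is extremal and periodic, so is $\mu_\psi$ for some
$\psi$, and (\ref{eq-onepoint}) forces $\psi=T\phi$. Since the
symmetries are transitive on patterns, all $24$ measures exist. They
are $2\Z^3$-invariant because the patterns are.

It remains to prove (ii). Let $x$ be on a chain of $\phi$, with
direction $i$, and let $g$ be the reflection that fixes this chain
pointwise and exchanges $e_{i+1}$ and $e_{i+2}$. It preserves the
family of chains, so one of the two corresponding symmetries $T$ fixes
$\phi$, and hence $\mu_\phi$. By (\ref{eq-Us}), $g$ exchanges the two
sets $U_s$ that belong to the type of $\phi$. So on a ground state
that extends $\phi$ and has one of these as its set of wrong edges,
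$T$ acts by reversing all the chains. As $gx=x$, this means that
$\eta_x=-1$. Therefore $\mu_\phi(\sigma_x)=-\mu_\phi(\sigma_x)$, and
Theorem \ref{thm-main} is proved. \qed

\section{Proof of Lemma \ref{lem-main}}\label{sec-lemma}

We prove the four estimates, without the factor $3$, on large tori,
and then transfer them to $\Z^3$. Let $L$ be a multiple of $10$ that
is large in terms of $\eps$, and write $\PP_L$ and $\E_L$ for
probability and expectation in the model on $(\Z/L\Z)^3$. Counting
incidences between wrong edges and plaquettes gives
$4|U|=3L^3+2|D|$. Hence
$$
\PP_L(\sigma)=\frac{\eps^{|D(\sigma)|/2}}{Z_L},\qquad
Z_L=\sum_\sigma\eps^{|D(\sigma)|/2}.
$$
Fix the frame in a pattern and sum over the spins of the $L^2/4$
chains. Each wrong edge along a chain costs a factor $\eps$, so
\begin{equation}\label{eq-Z}
Z_L\geq\left((1+\eps)^L+(1-\eps)^L\right)^{L^2/4}\geq
\exp\{\eps L^3/5\}.
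\end{equation}

The couplings are invariant under reflection in each plane $x_i=t$,
$t\in\Z$. Given the spins on two opposite planes of this kind, the two
halves of the torus are independent and their laws are mirror images.
So $\PP_L$ is reflection positive, and satisfies the {\em chessboard
estimate} of Fr\"ohlich, Israel, Lieb and Simon \cite{FILS} (see also
\cite[Chapter 10]{FV}, and \cite{HP} for rectangular blocks), which is
the following statement. Divide the torus along such planes into $n$
congruent rectangular blocks, with an even number in each direction.
For each block $B$ let $f_B\geq0$ be a function of the spins in the
closed block. Then
\begin{equation}\label{eq-chess}
\E_L\prod_Bf_B\leq\prod_B\|f_B\|,\qquad\mbox{where}\quad
\|f_B\|=\Bigl(\E_L\prod_{B'}f_{B,B'}\Bigr)^{1/n}
\end{equation}
and $f_{B,B'}$ is the copy of $f_B$ carried to $B'$ by successive
reflections in the dividing planes. Our blocks will be cells or
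$k$-tiles. The reflections preserve each $U_s$, so they preserve the
states of cells and the dullness of tiles.

The norms that we need are supplied by the next lemma, whose proof is
deferred to Section \ref{subsec-partition}.

\begin{lemma}\label{lem-partition}
There are constants $A,C>0$ such that the following hold for small
$\eps$ and large $L$. If $R$ is the number of bad cells in the torus,
then
\begin{equation}\label{eq-bad}
\E_L2^R\leq\exp\{C\eps L^3\}.
\end{equation}
If $F$ is either the number of lively $k$-tiles, for a fixed $k$, or
the number of cells that are not good with state $s$, for a fixed $s$,
then
\begin{equation}\label{eq-tension}
\E_L\exp\{-A\eps F\}\leq\exp\{-\eps L^3/10\}.
\end{equation}
\end{lemma}

For (a), suppose that every cell has at least $j$ defects among its
faces. Then $|D|\geq jL^3/2$. There are $2^{L^3}$ configurations and
$Z_L\geq1$, so the indicator that a cell has at least $j$ such faces
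has norm at most $2\eps^{j/4}$. Apply (\ref{eq-chess}) to the cells
that have a face in $P$, with $j$ the number of their faces in $P$.
There are at most $2|P|$ of them and their values of $j$ sum to
$2|P|$, so $\PP_L(P\subseteq D)\leq(4\sqrt\eps)^{|P|}$.

For (b), let $R_S$ be the number of bad cells in $S$. By
(\ref{eq-chess}) and (\ref{eq-bad}),
$\E_L2^{R_S}\leq\exp\{C\eps|S|\}$. For a large enough constant $C_0$,
Markov's inequality gives
$\PP_L(R_S>C_0\eps|S|)\leq\exp\{-\eps|S|\}$.

For (c) and (d), let $F_S$ be the number of members of $S$ that are
lively, or that are not good with their prescribed state. There are at
most $L^3$ blocks, so (\ref{eq-chess}) and (\ref{eq-tension}) give
$\E_L\exp\{-A\eps F_S\}\leq\exp\{-\eps|S|/10\}$. The prescribed state
may vary from cell to cell here, since each norm in (\ref{eq-chess})
involves only one of the states. With $\theta=1/(20A)$ we get
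$$
\PP_L(F_S\leq\theta|S|)\leq\exp\{A\eps\theta|S|-\eps|S|/10\}
=\exp\{-\eps|S|/20\}.
$$

We pass to a periodic Gibbs measure $\mu$ by a large deviation
argument, of a kind found in \cite{BK} and \cite{HP}. Let $\cal A$ be
one of the events in Lemma \ref{lem-main}, and $\rho$ the bound just
obtained for it on the torus. Choose a multiple $N$ of $10$ such that
$\mu$ is $N\Z^3$-invariant and the translates of $\cal A$ by $N\Z^3$
depend on disjoint sets of spins. If $j$ given translates all occur,
then so does the corresponding event for the union of the translated
sets $P$ or $S$. On a large torus this has probability at most
$\rho^j$.

Let $n=\Theta(L^3)$ be the number of translates determined by the
spins in $\{0,\ldots,L-1\}^3$, and let $X$ count those that occur. (In
this paragraph implied constants may depend on everything but $L$.)
Fix $q$ with $0<q<\mu({\cal A})$, and put $j=\lceil qn\rceil$. Since
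$X\leq n$ and $\mu(X)=\mu({\cal A})n$, we have
$\mu(X\geq j)\geq\mu({\cal A})-q$. The laws of the spins in this cube
under $\mu$ and under $\PP_L$ differ only through boundary terms, so
they agree up to a factor $\exp\{O(L^2)\}$. Hence
$$
\exp\{-O(L^2)\}\leq\PP_L(X\geq j)\leq\binom nj\rho^j\leq(e\rho/q)^j.
$$
Letting $L\to\infty$ gives $q\leq e\rho$. So
$\mu({\cal A})\leq3\rho$, and Lemma \ref{lem-main} follows. \qed

\subsection{Proof of Lemma \ref{lem-partition}}
\label{subsec-partition}

We first observe that
\begin{equation}\label{eq-count}
\mbox{at most $2^{3L^2+1+24|D|}$ configurations have a given set $D$ of
defects.}
\end{equation}
To see this, specify which of the $12$ edges of each bad cell are
wrong; there are at most $2|D|$ bad cells. For each of the $3L^2$ rows
of the torus that has no bad cell, specify its value. In any other
$i$-row, each maximal run of good cells ends at a face of a bad cell,
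and the wrong edge of that face determines $s_i$ along the run. So the
states of all good cells are determined. This determines $U(\sigma)$,
and hence $\sigma$ up to sign.

By Lemma \ref{lem-defect}(iii), each component of $D$ under the
relation of closeness has at least two elements. The number of
possible components of size $n$ is at most $L^3C^n$. Since
$R\leq2|D|$, it follows from (\ref{eq-count}) that
$$
\sum_\sigma2^R\eps^{|D|/2}\leq2^{3L^2+1}
\exp\Bigl\{L^3\sum_{n\geq2}(C\sqrt\eps)^n\Bigr\}.
$$
For large $L$ this gives (\ref{eq-bad}).

For (\ref{eq-tension}), set $\ell=\lfloor\alpha/\eps\rfloor$, where
$\alpha>0$ is a small constant to be chosen. Say that two plaquettes
are {\em linked} if their centres differ by at most $6$ in two of the
coordinates and by at most $3\ell$ in the third. Close plaquettes are
linked. Call the components of $D$ under this relation {\em groups},
and let $n_2$ be the number of groups of size two. We claim that
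\begin{equation}\label{eq-strings}
F\geq\ell n_2/15 .
\end{equation}

Let $\{p,p'\}$ be a group. By Lemma \ref{lem-exposed} there is an
exposed row $W$, in direction $i$ say, through a cell $X$ of $p$. No
defect other than $p'$ is linked to $p$. So $p$ is the only defect
among the faces of $X$, and the $\ell$ cells of $W$ on each side of
$X$ are good. By Lemmas \ref{lem-match} and \ref{lem-defect}(i), the
bit $s_i$ is constant on each of these two runs, and differs between
them.

If $F$ counts the cells that are not good with state $s$, then all
$\ell$ cells of one of the runs are counted. Suppose instead that $F$
counts lively $k$-tiles. Let $j=k+2$ if $i=k+1$, and let $j=k+1$
otherwise. On a dull $k$-tile, $s_i$ is constant in direction $j$.
Four other rows, translates of $W$ in direction $j$, pass through the
same $k$-tiles as $W$. Apart from $X$ there are at most three cells of
$p$ or $p'$, so one of these rows, $W'$, contains none of them. The
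$2\ell+1$ cells of $W'$ alongside $X$ and the two runs are then good,
and $s_i$ is constant on them. Along one of the runs, therefore, $W$
and $W'$ differ in $s_i$. Every $k$-tile that meets this run is
lively, and there are at least $\ell/5$ of them.

In either case the group accounts for at least $\ell/5$ of the objects
counted by $F$. Two groups that use the same direction $i$ cannot
account for the same object, since they would then be linked. So each
object is used at most three times, and (\ref{eq-strings}) follows.

Next we count the possible groups of size $n$. Such a group has at
most $n/2$ components under closeness. So it has a spanning tree of
linked pairs in which all but at most $n/2-1$ of the pairs are close.
A plaquette is close to $O(1)$ others and linked to $O(\ell)$.
Specifying a root, the shape of the tree, the edges that are not close
and all the displacements, we find at most $L^3C^n\ell^{n/2-1}$
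possibilities. By (\ref{eq-count}) and (\ref{eq-strings}),
\begin{eqnarray*}
\sum_\sigma e^{-A\eps F}\eps^{|D|/2}
&\leq&2^{3L^2+1}\exp\Bigl\{L^3\Bigl(C\eps e^{-A\eps\ell/15}
+\sum_{n\geq3}(C\eps)^{n/2}\ell^{n/2-1}\Bigr)\Bigr\}\\
&\leq&2^{3L^2+1}\exp\left\{C\eps L^3\left(e^{-A\alpha/30}
+\sqrt\alpha\right)\right\},
\end{eqnarray*}
provided that $\alpha$ is small enough for the series to be at most
twice its first term. The constant $C$ depends on neither $\alpha$ nor
$A$. Choose $\alpha$ small, and then $A$ large, so that the last
exponent is at most $\eps L^3/20$. For large $L$ the whole expression
is then at most $\exp\{\eps L^3/10\}$. Dividing by $Z_L$ and using
(\ref{eq-Z}) gives (\ref{eq-tension}). \qed

\end{document}
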